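\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bP}{\mathbb P}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\operatorname{sh}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{A weak type bound for rough maximal operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an $\alpha<1/3$ such that the planar maximal operator with a homogeneous kernel in $L(\log L)^\alpha$ is of weak type $(1,1)$. Over the field $\mathbb F_2((z))$ this fails for every $\alpha<1/3$.
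\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be homogeneous of degree zero on $\R^d$ and integrable on the unit sphere, and let
$$M_\Omega f(x)=\sup_{r>0}\,r^{-d}\int_{|y|\le r}|\Omega(y)|\,|f(x-y)|\,dy .$$
By the method of rotations $M_\Omega$ is bounded on $L^p$ for $p>1$. Christ \cite{ch} proved a weak type $(1,1)$ bound for $d=2$ and $\Omega\in L^q$, $q>1$. Christ and Rubio de Francia \cite{cr} proved it for $\Omega\in L\log L$ in all dimensions. Stein \cite[II.5.19]{st} asked whether $\Omega\in L^1$ is enough. Chen, Ji and Wang \cite{cjw} recently showed that it is not, and that in the plane $\Omega\in L(\log L)^{1/2}$ suffices. We lower this exponent to a number less than $1/3$.

\begin{theorem}\label{main}
There are $\alpha<1/3$ and $C<\infty$ such that for all $\Omega\in L(\log L)^\alpha(S^1)$ and $f\in L^1(\R^2)$,
$$\sup_{\lambda>0}\lambda\,|\{M_\Omega f>\lambda\}|\le C\Big(1+\int_{S^1}|\Omega|\log^\alpha(2+|\Omega|)\Big)\|f\|_1 .$$
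\end{theorem}

The number $1/3$ is a barrier. The definition of $M_\Omega$ makes sense over any local field, where Calder\'on--Zygmund decompositions, Plancherel's theorem and $T^*T$ arguments are all available. The next result shows that no proof of Theorem \ref{main} can work over all such fields.

\begin{theorem}\label{local}
On the plane over $\mathbb F_2((z))$ there is a kernel $\Omega$ which belongs to $L(\log L)^\alpha$ for every $\alpha<1/3$ and for which $M_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

We do not reach the optimal class in the real case. Our gain over $1/3$ is small, and we have not computed it. In the other direction, an example of Sun (see \cite{zj}) rules out $L(\log\log L)^\beta$ for $\beta<1$.

Suppose that $\|\Omega\|_1=1$ and $\|\Omega\|_\infty\le2^N$. The arguments of \cite{ch}, \cite{cr} gain once the radius exceeds the size of a Calder\'on--Zygmund cube by $CN$ dyadic scales, and so does the microlocal method of Seeger \cite{s96}, \cite{s14}. The problem lies in the remaining $CN$ scales. We estimate their contribution in $L^2$ by an energy. If this energy stays large over many radii, then the lines which carry it form, in the dual plane, a set that is far from straight at many scales. A quantitative form of Besicovitch's projection theorem then shows that the corresponding segments have a small union, and this union is added to the exceptional set. The projection theorem is where the real field is used.

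Several ingredients have earlier sources. Exceptional sets defined by a second stopping time occur in \cite{ch}, \cite{stw}. Chen, Ji and Wang \cite{cjw} select rays in the plane of slopes and intercepts and treat fine angular oscillation separately, and \S\ref{sloc} is in that spirit. Our orthogonality argument starts from Seeger's observation that a given frequency sees only a thin set of directions. Quantitative projection theorems were proved by Tao \cite{tao}, Nazarov, Peres and Volberg \cite{npv} and D\k{a}browski \cite{dab}, among others. We need a power bound without Ahlfors regularity, and we prove one in \S\ref{sproj}. The ideas of filling the gaps in a set of good directions and then enlarging that set come from \cite{bes} and \cite{dab}.

\medskip
\noindent{\it Notation.} Constants implied by $\lc$ are absolute, and $|E|$ is the Lebesgue outer measure of $E$. We put $e_a=(1,a)$ and $\omega(a,\delta)=\omega([a-\delta,a+\delta])$. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-i\langle x,\xi\rangle}dx$.

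\medskip
\noindent{\it This paper.} In \S\ref{sred} we deduce Theorem \ref{main} from Propositions \ref{ploc}, \ref{pL2} and \ref{pcov}. These are proved in \S\ref{sloc}, \S\ref{sL2} and \S\ref{scov}, the last by means of the projection estimate of \S\ref{sproj}. Theorem \ref{local} is proved in \S\ref{sex}, and \S\ref{sopen} lists some questions.

\section{Reductions and auxiliary estimates}\label{sred}

By symmetry we may assume that $\Omega\ge0$ is supported in $\{se_a:s>0,\ 0\le a<1\}$, and that $f\ge0$. Fix a smooth $\sigma\ge0$, supported in $[1/4,1]$, with $\sigma\ge1$ on $[3/8,3/4]$, and let $\sigma_j=2^{-j}\sigma(2^{-j}\cdot)$. For a measure $\omega$ on $[0,1)$ and a function $G$ on $\R^2\times[0,1)$ set
$$W_jG(x)=\iint G(x-se_a,a)\,\sigma_j(s)\,ds\,d\omega(a).$$
Functions on $\R^2$ are regarded as independent of $a$. With $d\omega=\Omega(e_a)da$ we have $M_\Omega f\lc\sup_jW_jf$.

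From now on $N$ is a large integer and $\omega$ is a probability measure with density at most $2^N$. We shall prove that for an absolute $c\in(0,1)$
\begin{equation}\label{goal}
\big\|\sup_jW_jf\big\|_{L^{1,\infty}}\lc N^{\alpha_0}(\log N)^5\|f\|_1,\qquad \alpha_0=\frac{1-c}{3-c}<\frac13 .
\end{equation}
This gives Theorem \ref{main} for any $\alpha\in(\alpha_0,1/3)$. Indeed, view $\Omega$ as a function of $a$, and for $k\ge1$ let
$$\Omega_k=2^{-k}+\Omega\,1_{\{2^{2^{k-1}}<\Omega\le2^{2^k}\}} .$$
Then $\Omega\le2\sum\Omega_k$, and \eqref{goal} applies to $\Omega_k/\|\Omega_k\|_1$ with $N\approx2^k$. Split the level $\lambda$ in proportion to $k^{-2}$. The weak type norm of $M_\Omega$ is then $\lc\sum_kk^72^{k\alpha_0}\|\Omega_k\|_1$, which has the required bound.

Given $f$, let $dm=f(p)\,dp\,d\omega(a)$. For a Borel set $\cS\subset\R^2\times[0,1)$ put $f_\cS=f1_\cS$, and define the {\it shadow}
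$$\sh_j\cS=\{p+se_a:(p,a)\in\cS,\ 0\le s\le2^j\}.$$
Then $\|W_if_\cS\|_1\lc m(\cS)$, and $W_if_\cS$ vanishes off $\sh_j\cS$ if $i\le j$. Define tubes and densities by
\begin{align*}
T_j(p,a,d)&=\{q:|q_1-p_1|\le2^j,\ |q_2-p_2-a(q_1-p_1)|\le d\},\\
D_j(p,a)&=\sup_{d>0}\frac{\omega(a,2^{-j}d)}{2^jd}\int_{T_j(p,a,d)}f .
\end{align*}

\begin{lemma}\label{shadow}
$|\sh_j\{D_j>\lambda\}|\lc\lambda^{-1}\|f\|_1$.
\end{lemma}

\begin{proof}
If $D_j(p,a)>\lambda$, then for some $d$ the set
$$T_j(p,a,d)\times[a-2^{-j}d,a+2^{-j}d]$$
has $m$-measure greater than $\lambda2^jd$. These $d$ are bounded. Vitali's procedure selects disjoint sets such that each set meets a selected one, with parameters $(p',a',d')$ and $d'\ge d/2$. The segment from $p$ to $p+2^je_a$ then lies in $T_{j+2}(p',a',9d')$. The areas of these tubes add up to $O(\lambda^{-1}\|f\|_1)$.
\end{proof}

The first proposition reduces matters to finitely many radii and bounded functions.

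\begin{proposition}\label{ploc}
Suppose that
\begin{equation}\label{reduced}
\big|\big\{\max_{0\le j\le8N}W_jf>1\big\}\big|\le A\|f\|_1
\end{equation}
for all $f\in L^1$ with $0\le f\le2^{200N}$. Then $f\mapsto\sup_jW_jf$ has weak type $(1,1)$ norm $\lc A+\log N$.
\end{proposition}

\subsection*{The energy}
Fix a nonzero $f$ as in \eqref{reduced}. Choose nested partitions $\cI_g$, $g\ge0$, of $[0,1)$ into $2^g$ half-open intervals of $\omega$-measure $2^{-g}$. Note that $|I|\ge2^{-g-N}$ for $I\in\cI_g$. Let $a_I$ be the left endpoint of $I$. For $G=f_\cS$ put $G_I=\int_IG(\cdot,a)\,d\omega(a)$ and
$$\cE_j(\cS)=\sum_{g\ge0}\sum_{I\in\cI_g}\frac1{4^j|I|}\int G_I(p)\int_{T_j(p,a_I,2^j|I|)}G_I(q)\,dq\,dp .$$

\begin{proposition}\label{pL2}
If $0\le j\le8N$ and $D_j\le N$ on $\cS$, then
$$\big\|\max_{j\le k\le8N}W_kf_\cS\big\|_2^2\lc(\log N)^3\big(\cE_j(\cS)+m(\cS)\big).$$
\end{proposition}

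Sets of large energy are removed by the next proposition. The gain over $1/3$ comes from the constant $c$ in it.

\begin{proposition}\label{pcov}
There is an absolute $c\in(0,1)$ with the following property. Let $\Lambda\ge1$, and let $L$ be an integer with $10\log_2N\le L\le N$. Suppose that $D_{j-L}\le N$ on $\cS$ and
\begin{equation}\label{large}
\cE_j(\cS)>\Lambda\,m(\cS)+N^{-1}\|f\|_1 .
\end{equation}
Then there is a Borel set $\cS'\subset\cS$ with $m(\cS')\ge N^{-4}\|f\|_1$ and
$$|\sh_{j-L}\cS'|\lc(\log N)^3\,\Lambda^{-1}(N/L)^{1-c}\,m(\cS').$$
\end{proposition}

We now prove \eqref{goal}. Take $\Lambda=L=\lceil N^{\alpha_0}\rceil$, so that $\Lambda^{-1}(N/L)^{1-c}\le L$. Let $s_0(p,a)$ be the largest $i\in[0,8N]$ with $D_i(p,a)>N$, or $-1$ if there is none.

Run through $j=8N,8N-1,\dots,L$. At stage $j$ call a pair $(p,a)$ {\it available} if $s_0(p,a)<j-L$ and the pair has not yet been removed. As long as some set of available pairs satisfies \eqref{large}, remove the subset $\cS'$ given by Proposition \ref{pcov} and put $s=j-L$ on it. There are at most $N^4$ removals. On the pairs never removed put $s=s_0$.

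Let $E=\bigcup_{i\ge0}\sh_i\{s=i\}$. The removed sets are disjoint, so Lemma \ref{shadow} and Proposition \ref{pcov} give
$$|E|\lc L(\log N)^3\|f\|_1 .$$
Every pair with $s<j-L$ is still available at the end of stage $j$. Hence $D_j\le N$ on $\{s<j-L\}$, and no subset of this set satisfies \eqref{large}.

Outside $E$ we have
$$W_jf=W_jf_{\{j-L\le s<j\}}+W_jf_{\{s<j-L\}} .$$
The $L^1$ norms of the first terms add up to $O(L\|f\|_1)$. To treat the second terms, let $B\subset[0,8N]$ be a dyadic interval of integers, and put $j_B=\max B$ and $\cS_B=\{s+L+1\in B\}$. Then $\cS_B\subset\{s<j_B-L\}$. Each interval $[0,j]$ is a disjoint union of dyadic intervals of different lengths. Therefore
$$\max_jW_jf_{\{s<j-L\}}\le\sum_{l}\Big(\sum_{\#B=2^l}\ \max_{j_B\le k\le8N}(W_kf_{\cS_B})^2\Big)^{1/2}.$$
There are $O(\log N)$ values of $l$. For each of them the sets $\cS_B$ are disjoint and $O(N)$ in number. By Proposition \ref{pL2} the square of the $L^2$ norm of the right side is $\lc L(\log N)^5\|f\|_1$. Chebyshev's inequality now gives \eqref{reduced} with $A\lc L(\log N)^5$, and \eqref{goal} follows from Proposition \ref{ploc}.

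\section{Proof of Proposition \ref{ploc}}\label{sloc}

Let $\chi\ge0$ be smooth and supported in the unit disc, with $\int\chi=1$, and let $\chi_w=w^{-2}\chi(\cdot/w)$. Writing $d(q)=|q_2-p_2-a(q_1-p_1)|$, put
$$U_{j,\delta}(p,a)=\int_{T_j(p,a,2^j\delta)}\frac{\omega(a,2^{2-j}d(q))}{2^jd(q)}\,f(q)\,dq .$$
The fraction in this integral is $O(2^{N-2j})$.

\begin{lemma}\label{high}
If $0\le G\le f$, $0<\delta\le1$ and $0<w\le2^j\delta$, then
$$\|W_jG-\chi_w*W_jG\|_2^2\lc\iint G\cdot\Big(U_{j,\delta}+\frac{w}{2^{3j}\delta^2}\int_{|q-p|\le2^{j+3}}f(q)\,dq\Big)dp\,d\omega .$$
\end{lemma}

\begin{proof}
By scaling let $j=0$. The left side is at most $2\sup_{|h|\le w}(\Gamma(0)-\Gamma(h))$, where
\begin{align*}
\Gamma(h)&=\int W_0G(x)\,W_0G(x+h)\,dx\\
&=\int\frac{\sigma(s)\sigma(s')}{|a-a'|}\,G(p,a)G(q,a')\,dp\,dq\,d\omega(a)\,d\omega(a').
\end{align*}
Here $s,s'$ are determined by $p+se_a+h=q+s'e_{a'}$.

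If $|a-a'|>\delta$, then changing $h$ to $0$ moves $s$ and $s'$ by $O(w/\delta)$. So the kernel changes by $O(w\delta^{-2})$, and it vanishes unless $|p-q|\le8$.

The region $|a-a'|\le\delta$ contributes a nonnegative amount to $\Gamma(h)$, so we need only bound its contribution to $\Gamma(0)$. For $h=0$ we have $q_1-p_1=s-s'$ and $d(q)=s'|a-a'|$. Thus $d(q)\le|a-a'|\le4d(q)$ on the support of the kernel. Integration in $a'$ and $q$ gives $O(U_{0,\delta}(p,a))$.
\end{proof}

We first extend \eqref{reduced}. Let $R=2^{8N}$, and suppose only that $f\ge0$ is integrable and has integral $O(R^2)$ over every disc of radius $8R$. We claim that
\begin{equation}\label{mid}
\big|\big\{\max_{0\le j\le8N}W_jf>3\big\}\big|\lc(A+\log N)\|f\|_1 .
\end{equation}
Take $\delta=2^{-30N}$ and $w=2^{-80N}$. Then $w\delta^{-2}R^2=2^{-4N}$ and $\chi_w*f\le2^{200N}$. Define $D_j^\circ$ like $D_j$, but with the integral taken over $T_0(p,a,d)$. For $j\ge0$ we have $D_j^\circ\le D_j$ and $D_{j+1}^\circ\le D_j^\circ/2$.

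Write $U_{j,\delta}=U'+U''$, according as $|q_1-p_1|\le1$ or not. If $|q_1-p_1|>1$, the slopes $a$ with $d(q)\le2^j\delta$ lie in an interval of length $2R\delta$. Hence for every $p$
$$\int U''(p,a)\,d\omega(a)\lc2^{2N}R^3\delta=2^{-4N}.$$
For $d\le1$ let $F(d)=\int_{T_0(p,a,d)}f$. This is a continuous nondecreasing function, and $F\lc R^2$. The fraction defining $U'$ is $\lc\min(2^N,D_j^\circ/F(d(q)))$. Integrate with respect to $dF$ and split at $F=2^{-2N}$. This gives
$$U'\lc2^{-N}+ND_j^\circ .$$
So with $\cS_j=\{D_j^\circ\le N^{-2}\}$, Lemma \ref{high} yields
$$\sum_{j=0}^{8N}\|W_jf_{\cS_j}-\chi_w*W_jf_{\cS_j}\|_2^2\lc\|f\|_1 .$$
Moreover $\chi_w*W_jf_{\cS_j}\le W_j(\chi_w*f)$, to which \eqref{reduced} applies. Each pair satisfies $N^{-2}<D_j^\circ\le N$ for only $O(\log N)$ values of $j$, so these terms contribute $O(\log N\,\|f\|_1)$ in $L^1$. The pairs with $D_j^\circ>N$ contribute only on $\bigcup_j\sh_j\{D_j>N\}$, which has measure $O(\|f\|_1)$ by Lemma \ref{shadow}. This proves \eqref{mid}.

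Now let $f\in L^1$ be arbitrary and nonnegative. Make a Calder\'on--Zygmund decomposition $f=g+\sum b_Q$ at height $1$, and let $B_k$ be the sum of the $b_Q$ with side length $2^k$. Then $|W_jg|\lc1$. If $k\ge j$, then $W_jB_k$ is supported in $\bigcup3Q$, a set of measure $O(\|f\|_1)$.

For $n\ge8N$ take $\delta=2^{-n/4}$ and $w=2^{j-3n/4}$. The function $|B_{j-n}|$ has integral $O(4^j\delta)$ over each $T_j(p,a,2^j\delta)$, and $O(4^j)$ over each disc of radius $2^{j+3}$. Apply Lemma \ref{high} to the positive and negative parts of $B_{j-n}$. Then
$$\|W_jB_{j-n}-\chi_w*W_jB_{j-n}\|_2^2\lc2^{N-n/4}\|B_{j-n}\|_1 .$$
Since $\int b_Q=0$, we also have $\|\chi_w*W_jB_{j-n}\|_1\lc2^{-n/4}\|B_{j-n}\|_1$. Sum over $j$ and then over $n$. It follows that $\sum_{n\ge8N}\sup_j|W_jB_{j-n}|\le1$ outside a set of measure $O(\|f\|_1)$.

Finally, if $8Nl\le j<8N(l+1)$, the terms with $0<n<8N$ are bounded by $W_jf_l$, where
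$$f_l=\sum_{|k-8Nl|<8N}|B_k| .$$
After scaling, \eqref{mid} applies to each $f_l$. Since $\sum_l\|f_l\|_1\lc\|f\|_1$, we obtain the weak type bound at one fixed level, and hence at all levels. \qed

\section{Proof of Proposition \ref{pL2}}\label{sL2}

Choose an even Schwartz function $\psi\ge\sigma$ with $\widehat\psi$ supported in $[-1,1]$. Define $V_k$ like $W_k$, with $\psi$ in place of $\sigma$, and let $G=f_\cS$. It suffices to show that for any $j=k_0<k_1<\dots<k_r$
\begin{equation}\label{sq}
\|V_jG\|_2^2+\sum_i\|V_{k_i}G-V_{k_{i+1}}G\|_2^2\lc\cE_j(\cS)\log N+m(\cS).
\end{equation}
Indeed, $V_kG-V_jG$ is a sum of increments over dyadic intervals of different lengths. So \eqref{sq} bounds the square of the $L^2$ norm of the maximum, with the Rademacher--Menshov loss $(\log N)^2$.

We shall use that for integrable $h\ge0$
\begin{equation}\label{box}
\int_{|\langle\xi,e_a\rangle|\le2^{-j},\ |\xi_2|\le2/d}|\widehat h(\xi)|^2d\xi\lc\frac1{2^jd}\int h(p)\int_{T_j(p,a,d)}h(q)\,dq\,dp .
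\end{equation}
After a linear change of variables this holds because the Fourier transform of $(1-|x_1|)_+(1-|x_2|)_+$ is nonnegative, and is bounded below on $[-2,2]^2$.

Write $G_a=G(\cdot,a)$, and $G_D=\int_DG_a\,d\omega$ for $D\subset[0,1)$. Fix $\xi$. The sets
$$J_k(u)=\{a\in[0,1):|\langle\xi,e_a\rangle|\le2^{-k}u\},\qquad k\ge j,\quad 0<u\le1,$$
are intervals. They decrease with $k$ and lie in $J=J_j(1)$. Also
$$\widehat{V_kG}(\xi)=-\int_0^1\widehat{G_{J_k(u)}}(\xi)\,\widehat\psi\,'(u)\,du .$$
By Minkowski's inequality it is enough to estimate $\sum_i|\widehat{G_{D_i}}(\xi)|^2$ uniformly over disjoint intervals $D_i\subset J$.

Up to an $\omega$-null set, each $D_i$ is a disjoint union of intervals from $\bigcup_g\cI_g$ contained in it, with at most two from each $\cI_g$. Thus
$$\Big(\sum_i|\widehat{G_{D_i}}(\xi)|^2\Big)^{1/2}\le\sqrt2\sum_{g:\,2^{-g}\le\omega(J)}\Big(\sum_{I\in\cI_g,\ I\subset J}|\widehat{G_I}(\xi)|^2\Big)^{1/2}.$$
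The inner sum is at most $2^{-g}\int_J|\widehat{G_a}(\xi)|^2d\omega$. We use this when $2^{-g}\le N^{-2}\omega(J)$, and the Cauchy--Schwarz inequality for the other $O(\log N)$ values of $g$. This gives
\begin{equation}\label{two}
\sum_i|\widehat{G_{D_i}}(\xi)|^2\lc\log N\sum_g\sum_{\substack{I\in\cI_g\\ I\subset J}}|\widehat{G_I}(\xi)|^2+\frac{\omega(J)}{N^2}\int_J|\widehat{G_a}(\xi)|^2d\omega(a).
\end{equation}

If $I\subset J$, then $|\langle\xi,e_{a_I}\rangle|\le2^{-j}$ and $|\xi_2||I|\le2^{1-j}$. By \eqref{box} the first term of \eqref{two} has integral $O(\cE_j(\cS)\log N)$ in $\xi$.

For the second term fix $a$. For $g\ge1$ let $d_g$ be the least $d$ with $\omega(a,2^{-j}d)=2^{-g}$. If $a\in J$ and $2^{-g}<\omega(J)\le2^{1-g}$, then $|\xi_2|\le2/d_g$. We have $D_j\le N$ on $\cS$ and $f\le2^{200N}$, so \eqref{box} gives
\begin{align*}
\int_{\{\xi:\,a\in J\}}\omega(J)|\widehat{G_a}|^2d\xi&\lc\sum_g\int G_a(p)\,\frac{2^{-g}}{2^jd_g}\int_{T_j(p,a,d_g)}f(q)\,dq\,dp\\
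&\lc\sum_g\min(N,2^{200N-g})\,\|G_a\|_1\lc N^2\|G_a\|_1 .
\end{align*}
Hence the second term of \eqref{two} has integral $O(m(\cS))$. This proves \eqref{sq}. \qed

\section{Proof of Proposition \ref{pcov}}\label{scov}

Let $\pi_\theta p=p_1\cos\theta+p_2\sin\theta$. We rely on the following estimate, which is proved in \S\ref{sproj}.

\begin{proposition}\label{pproj}
Let $\mu$ be a finite Borel measure on $\R^2$ and let $\eta>0$. For $0\le g\le H$ let $\cQ_g$ be a countable family of disjoint Borel sets, with union $E_g$. Suppose that each member of $\cQ_{g+1}$ lies in a member of $\cQ_g$. Let each set $Q$ be given a positive number $r(Q)\ge\operatorname{diam}Q$. For $p\in E_g$ let $Q_g(p)$ be the member of $\cQ_g$ containing $p$, and let $r_g(p)=r(Q_g(p))$. Assume:
\begin{enumerate}
\item[(i)] $\mu(Q)\ge\eta\,r(Q)$ for all $Q$.
\item[(ii)] $r_{g+1}\le r_g/2$ on $E_{g+1}$.
\item[(iii)] If $g<H$, $Q\in\cQ_g$, and $A\subset Q\cap E_{g+1}$ is a Borel set with $\mu(A)\ge\frac9{10}\mu(Q)$, then $A$ contains points $p,p',p''$ such that $|p'-p|,|p''-p|\ge r_{g+1}(p)$ and the lines $pp'$ and $pp''$ make an angle of at least $1/2$.
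\end{enumerate}
Then, for an absolute $c\in(0,1)$,
$$\int_0^{2\pi}|\pi_\theta E_H|\,d\theta\lc(1+H)^{-c}\,\eta^{-1}\mu(\R^2).$$
\end{proposition}

To prove Proposition \ref{pcov} we rescale so that $j=L$. Thus $D_0\le N$ on $\cS$. If $n\le p_1<n+1$, let $b(p,a)=p_2-a(p_1-n)$. Let $\mu_n$ be the image of the restriction of $m$ to $\cS\cap\{n\le p_1<n+1\}$ under the map $(p,a)\mapsto(a,b(p,a))$.

For $I\in\cI_g$ let $d_I$ be the power of two with $2^L|I|\le d_I<2^{L+1}|I|$. A {\it cell of level $g$} consists of an integer $n$ and a rectangle $Q=I\times B$, where $I\in\cI_g$ and $B$ is a dyadic interval of length $d_I$. For fixed $n$ the cells form nested partitions. We suppress $n$ and write $\mu(Q)=\mu_n(Q)$ and $\Theta(Q)=\mu(Q)/d_I$. A pair $(p,a)\in\cS$ {\it belongs} to the cell if $n\le p_1<n+1$ and $(a,b(p,a))\in Q$.

We first show that
\begin{equation}\label{cells}
\cE_L(\cS)\lc\sum_Q\mu(Q)\Theta(Q).
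\end{equation}
Fix $I$, and tile the plane by parallelograms $P$ of slope $a_I$, horizontal length $2^L$ and vertical side $d_I$. The term of $I$ in $\cE_L(\cS)$ is $\lc(2^Ld_I)^{-1}\sum_P(\int_PG_I)^2$. The pairs in $P\times I$ belong to $O(2^L)$ cells with base $I$, and each cell arises from $O(1)$ of the $P$. So \eqref{cells} follows from the Cauchy--Schwarz inequality.

Next let $(p,a)$ belong to $Q=I\times B$, and let $d\ge|I|$. If $(q,a')$ belongs to $Q$ and $|b(q,a')-b(p,a)|\le d$, then $q\in T_0(p,a,2d)$. Since $D_0(p,a)\le N$ we obtain
\begin{align}
\mu\big(Q\cap\{|b-b(p,a)|\le d\}\big)&\le2Nd,\label{up1}\\
\Theta(Q)\,\omega(a,3d_I)&\le3N\omega(I).\label{up2}
\end{align}
In particular $\Theta(Q)\le2N$. At level $g$ we also have $\Theta(Q)\le\omega(I)\|f\|_\infty\le2^{200N-g}$.

Call $Q$ {\it dense} if $\Theta(Q)\ge N^{-3}$. Dense cells have level at most $201N$, and the other cells contribute $O(N^{-2}\|f\|_1)$ to \eqref{cells}. Put $k=\lceil20\log_2N\rceil$. Let $Q'=I'\times B'$ be a dense cell contained in $Q=I\times B$, at least $k$ levels below it. By \eqref{up2}, for every $(p,a)$ belonging to $Q'$,
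\begin{equation}\label{isol}
\omega(a,3d_{I'})\le3N^4\omega(I')\le3N^{-16}\omega(I),\qquad\text{and hence}\quad|I|\ge3d_{I'} .
\end{equation}
So $|I|\ge2^L|I'|$. The bases of dense cells have length at least $2^{-202N}$. Therefore each pair belongs to $O(kN/L)$ dense cells.

Let $Q_p$ be the set of $a$ such that $(p,a)$ belongs to $Q$. Call $Q$ {\it thin} if more than half of its mass comes from points $p$ with $\omega(Q_p)<N^{-10}\omega(I)$. For given $p$ and $I$ at most two cells have $Q_p\ne\emptyset$. So the thin cells of one level have total mass at most $4N^{-10}\|f\|_1$. The thin dense cells thus contribute $O(N^{-8}\|f\|_1)$ to \eqref{cells}.

By \eqref{large}, the dense cells that are not thin contribute $\gc\Lambda m(\cS)+N^{-1}\|f\|_1$. Call such a cell {\it marked} if $\eta\le\Theta(Q)<2\eta$. Let $\cS'$ be the set of pairs which belong to at least $H$ marked cells. By dyadic pigeonholing we can choose $\eta\le2N$ and $1\le H\lc kN/L$ so that
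\begin{equation}\label{pigeon}
\eta H\,m(\cS')\gc(\log N)^{-2}\big(\Lambda m(\cS)+N^{-1}\|f\|_1\big).
\end{equation}
Since $\eta H\lc N^2$, it follows that $m(\cS')\ge N^{-4}\|f\|_1$.

Fix $n$. For $0\le g\le H'=\lfloor(H-1)/k\rfloor$ let $\cQ_g$ consist of the marked cells that have exactly $gk$ marked strict ancestors. Put $r(I\times B)=2d_I$. The part of $\cS'$ over $[n,n+1)$ is mapped into $E_{H'}$. Condition (i) holds with $\eta/2$, and (ii) follows from \eqref{isol}.

To verify (iii), let $Q=I\times B$ and $A$ be given. Because $Q$ is not thin, there is a point $p$ for which
$$A_p=\{a\in Q_p:(a,b(p,a))\in A\}$$
satisfies $\omega(A_p)\ge\frac12N^{-10}\omega(I)$. Otherwise $Q\setminus A$ would carry a quarter of the mass of $Q$. Choose $a\in A_p$, let $\ell=(a,b(p,a))$, and let $Q'=I'\times B'$ be the member of $\cQ_{g+1}$ containing $\ell$.

By \eqref{isol} there is $a'\in A_p$ with $|a'-a|>3d_{I'}$. The point $\ell'=(a',b(p,a'))$ lies in $A$, and the line $\ell\ell'$ makes an angle of at most $\pi/4$ with the $a$-axis. Now use \eqref{up1} with $d=100|I|$. Since $200N|I|\le200N^{-9}d_I<\mu(Q)/2$, there is $\ell''\in A$ whose $b$-coordinate differs from that of $\ell$ by more than $100|I|$. The line $\ell\ell''$ makes an angle of at most $1/100$ with the $b$-axis. Both $\ell'$ and $\ell''$ are at distance at least $r(Q')$ from $\ell$. This proves (iii).

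The shadow of the part of $\cS'$ over $[n,n+1)$ is contained in
$$\{(n+t,\,b+ta):0\le t\le2,\ (a,b)\in E_{H'}\},$$
whose area is $\lc\int|\pi_\theta E_{H'}|\,d\theta$. Apply Proposition \ref{pproj}, sum over $n$, and use \eqref{pigeon}. We get
$$|\sh_0\cS'|\lc(k/H)^{c}\eta^{-1}m(\cS)\lc(\log N)^2k^cH^{1-c}\Lambda^{-1}m(\cS').$$
Since $H\lc kN/L$, this is the asserted bound. \qed

\section{Proof of Proposition \ref{pproj}}\label{sproj}

A finite family of intervals has a subfamily with the same union and overlap at most two. We use this in the following form.
\begin{enumerate}
\item[(C)] Let $\nu_1,\nu_2$ be locally finite measures on $\R$. If $O$ is a union of bounded open intervals $I$ with $\nu_1(I)\le\nu_2(I)$, then $\nu_1(O)\le2\nu_2(O)$.
\end{enumerate}

For $p\in E_h$ let $\Pi_h(p,\theta)$ be the open $r_h(p)$-neighborhood of $\pi_\theta Q_h(p)$. It is an interval of length at most $3r_h(p)$. It contains the $r_h(p)$-neighborhood of $\pi_\theta p$ and lies in the $2r_h(p)$-neighborhood. For $g\le h$ define
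$$\rho_{g,h}(p,\theta)=\sup_{I\supset\Pi_h(p,\theta)}\frac{\mu(Q_g(p)\cap\pi_\theta^{-1}I)}{|I|},$$
where $I$ runs over bounded open intervals. Put $\rho_{g,h}=\infty$ for $p\notin E_h$. This Borel function is constant in $p$ on each member of $\cQ_h$. It is nondecreasing in $h$, nonincreasing in $g$, and at least $\eta/3$ by (i). Let
$$\Phi(g,h)=\iint\rho_{g,h}^{-1}\,d\mu\,d\theta\lc\eta^{-1}\mu(\R^2).$$

\begin{lemma}\label{step}
There are absolute $K\in\mathbb N$ and $\eps>0$ such that if $g_0<\dots<g_K$ and $g_i-g_{i-1}\ge11$, then
$$\Phi(g_0,g_K)\le(1-\eps)\max_{1\le i\le K}\Phi(g_{i-1},g_i).$$
\end{lemma}

The lemma implies the proposition. By induction,
$$\Phi(g,g+11K^n)\lc(1-\eps)^n\eta^{-1}\mu(\R^2).$$
So $\Phi(0,H)\lc(1+H)^{-2c}\eta^{-1}\mu(\R^2)$ for some $c\in(0,1)$. Fix $\theta$ and $u>0$. By (C), the members of $\cQ_H$ on which $\rho_{0,H}>u$ project into a set of measure at most $2\mu(\R^2)/u$. By (i), the other members have $\sum r(Q)\le u\eta^{-1}\int\rho_{0,H}^{-1}\,d\mu$. Now integrate in $\theta$ and take $u=\eta(1+H)^c$.

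\begin{proof}[Proof of Lemma \ref{step}]
Suppose that the inequality fails. We shall choose a maximal interval of directions in which the density is mostly bounded. We then show that most of the measure lies near a graph of almost constant slope, and conclude that the interval can be doubled.

Relabel $g_i$ as $i$, and put $\beta=2^{-10}$ and $\gamma=10^{-5}$. Then $r_{i+1}\le\beta r_i$, and (iii) holds with both distances at least $r_{i+1}(p)/\beta$. We shall take $K$ large, then $\delta$ small, then $\eps$ small. Implied constants do not depend on these three numbers.

The function
$$\Delta=\sum_{i=1}^K\big(\rho_{i-1,i}^{-1}-\rho_{0,K}^{-1}\big)$$
has nonnegative terms, and $\iint\Delta\,d\mu\,d\theta<2K\eps\,\Phi(0,1)$. Hence there is $Q\in\cQ_1$ with
$$\iint\Delta\,d\bP\,d\theta<2K\eps\int\frac{d\theta}{\rho(\theta)} .$$
Here $\bP=\mu|_Q/\mu(Q)$, and $\rho(\theta)$ is the value of $\rho_{0,1}$ on $Q$. Integration in $u$ against $u^{-2}du$ shows that for some $u>0$
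$$(\bP\times d\theta)\{\Delta>\delta/u\}<4K\eps\delta^{-1}|S_0|,\qquad S_0=\{\theta:u/2<\rho(\theta)\le u\}.$$
Put $S=\{\theta:\rho(\theta)\le32u\}$ and $B_p=\{\theta:\Delta(p,\theta)>\delta/u\}$. Let $\eps$ be a small multiple of $\delta^3/K$. By the Hardy--Littlewood maximal theorem and Fubini's theorem, there are a density point $\theta_0\in S_0$ of $S$ and a Borel set $A_1\subset Q$ with $\bP(A_1)\ge1-\delta$ such that
\begin{equation}\label{Bp}
\theta_0\notin B_p,\qquad|B_p\cap[\theta_0-t,\theta_0+t]|\le\delta t\qquad(p\in A_1,\ 0<t\le1).
\end{equation}
Let $\tau$ be the largest number in $(0,1/100]$ for which
\begin{equation}\label{tau}
|[\theta_0-t,\theta_0+t]\setminus S|\le\sqrt\delta\,t\qquad(0<t\le\tau).
\end{equation}
Use orthonormal coordinates $(x_p,y_p)$ in which $\pi_{\theta_0+t}\,p=y_p\cos t+x_p\sin t$.

Let $p\in Q$ and $\theta\in S\setminus B_p$. Each term of $\Delta(p,\theta)$ is then at most $\delta/u$. From the first term we get $p\in E_K$ and
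\begin{equation}\label{U}
\rho_{0,K}(p,\theta)\le64u;\qquad u/2\le\rho_{0,K}(p,\theta)\le2u\ \text{ if }\theta=\theta_0 .
\end{equation}
From the other terms we get $\rho_{i-1,i}\ge(1-64\delta)\rho_{0,K}$. So for $2\le i\le K$ there is an open interval $I_i=I_i(p,\theta)\supset\Pi_i(p,\theta)$ with
\begin{equation}\label{R}
\begin{aligned}
\mu\big(Q_{i-1}(p)\cap\pi_\theta^{-1}I_i\big)&\ge(1-65\delta)\rho_{0,K}|I_i|,\\
\mu\big((Q\setminus Q_{i-1}(p))\cap\pi_\theta^{-1}I_i\big)&\le65\delta\,\rho_{0,K}|I_i| .
\end{aligned}
\end{equation}
The second line follows from the first and the definition of $\rho_{0,K}$. Since $\mu(Q_{i-1}(p))\le3r_{i-1}(p)\rho_{0,K}$, we also have $|I_i|\le6r_{i-1}(p)$.

\medskip
\noindent{\it Step 1: filling the gaps.} We claim that for $p\in A_1$, $w\ge r_{K-1}(p)$ and $s\ge w/\tau$,
\begin{equation}\label{class}
\mu\{q\in Q:|y_q-y_p|\le w,\ s\le|x_q-x_p|\le3s\}\lc\sqrt\delta\,uw .
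\end{equation}
Take $p$ as the origin. Let $Y$ be the part of this set with $x_q>0$; the other part is symmetric. The set $Y$ is disjoint from $Q_{K-1}(p)$. Put $\tau'=w/s\le\tau$. For $q\in Y$ we have $|q|\le4s$ and
$$\pi_{\theta_0+t}\,q=|q|\sin(t-t(q)),\qquad t(q)=-\arctan(y_q/x_q)\in[-\tau',\tau'].$$
Let $\varsigma$ be the image of $\mu|_Y$ under $q\mapsto t(q)$. By \eqref{Bp} and \eqref{tau} there is a compact $F\subset[-\tau',\tau']$, with complement of measure at most $3\sqrt\delta\,\tau'$, such that $\theta_0+F\subset S\setminus B_p$.

For $t\in F$ let $J_t=t-(4s)^{-1}I_K(p,\theta_0+t)$. If $t(q)\in J_t$, then $\pi_{\theta_0+t}\,q\in I_K(p,\theta_0+t)$. So \eqref{U} and \eqref{R} give $\varsigma(J_t)\lc\delta us|J_t|$. All the $J_t$ lie in $[-3\tau',3\tau']$. By (C) their union has $\varsigma$-measure $O(\delta uw)$.

This union contains $F$, and it contains each component of $[-\tau',\tau']\setminus F$ of length less than $r_K(p)/(4s)$. Consider any other component. Let $l$ be its length and $t\in F$ one of its endpoints. If $t(q)$ lies in it, then $\pi_{\theta_0+t}\,q$ lies in $(-9sl,9sl)$. This interval contains $\Pi_K(p,\theta_0+t)$. By \eqref{U} the component has $\varsigma$-measure $O(usl)$. Summing over the components gives \eqref{class}.

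\medskip
\noindent{\it Step 2: separation and lower density.} Let $2\le i\le K$, and let $R\in\cQ_{i-1}$ be contained in $Q$. Let $O_R$ be the union of the intervals $I_i(p,\theta_0)$ for $p\in A_1\cap R$. By \eqref{R} and (C),
$$\mu\{q\in Q\setminus R:y_q\in O_R\}\lc\delta\mu(R).$$
Remove all these sets from $A_1$. The remaining set $A_2$ has $\bP(Q\setminus A_2)\lc K\delta$. For $p,q\in A_2$ and $2\le i\le K$,
\begin{equation}\label{sep}
Q_{i-1}(p)\ne Q_{i-1}(q)\quad\Longrightarrow\quad|y_p-y_q|\ge\max(r_i(p),r_i(q)).
\end{equation}

Let $O=\bigcup_{p\in A_1}I_2(p,\theta_0)$, and let $\nu$ be the image of $\mu|_Q$ under $y$. By \eqref{U}, \eqref{R} and (C) we have $|O|\le8\mu(Q)/u$. Remove from $A_2$ every point $p$ such that $y_p$ lies in an open interval $I$ with
$$\nu(I)<\gamma u|I\cap O|\qquad\text{or}\qquad\nu(I)<2\mu\big((Q\setminus A_2)\cap y^{-1}I\big).$$
By (C) the remaining set $A_3$ has $\bP(Q\setminus A_3)\le16\gamma+O(K\delta)\le17\gamma$. If an open interval $I\subset O$ meets $y(A_3)$, then
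\begin{equation}\label{low}
\mu(A_2\cap y^{-1}I)\ge\gamma u|I|/2 .
\end{equation}

\medskip
\noindent{\it Step 3: a Lipschitz graph.} Let $p,q\in A_3$. Suppose that $y_p,y_q$ lie in the same component of $O$ and that $Q_{K-2}(p)\ne Q_{K-2}(q)$. We claim that
\begin{equation}\label{lip}
|x_p-x_q|\le6\tau^{-1}|y_p-y_q| .
\end{equation}
Choose an open interval $I\subset O$ containing $y_p$ and $y_q$, of length $w\le2|y_p-y_q|$. Let $Z=A_2\cap y^{-1}I$. For each $z\in Z$, the set $Q_{K-2}(z)$ misses $p$ or $q$. So $r_{K-1}(z)\le w$ by \eqref{sep}.

Let $d$ be the diameter of $x(Z)$, and choose $z_1,z_2\in Z$ with $|x_{z_1}-x_{z_2}|\ge2d/3$. Every $z\in Z$ satisfies $d/3\le|x_z-x_{z_k}|\le d$ for $k=1$ or $k=2$. If $d/3\ge w/\tau$, then \eqref{class} gives $\mu(Z)\lc\sqrt\delta\,uw$, contrary to \eqref{low}. Hence $d<3w/\tau$, which proves \eqref{lip}.

On each component $O'$ of $O$ that meets $y(A_3)$ define
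$$\varphi(y)=\inf\{x_q+6\tau^{-1}|y-y_q|:q\in A_3,\ y_q\in O'\}.$$
Put $\varphi=0$ on the other components. Then $h=\varphi'1_O$ satisfies $|h|\le6/\tau$. By \eqref{lip},
\begin{equation}\label{near}
|\varphi(y_p)-x_p|\le r_{K-2}(p)\qquad(p\in A_3).
\end{equation}

\medskip
\noindent{\it Step 4: a generation with almost constant slope.} For $l\ne0$ let $\cA_l(y)=l^{-1}\int_y^{y+l}h$. We use Bourgain's variational inequality \cite[\S3]{bo}: the $3$-variation of $l\mapsto\cA_l(y)$ on $(0,\infty)$ has $L^2(dy)$ norm $O(\|h\|_2)$. The same is true on $(-\infty,0)$. Plancherel's theorem gives $\sum_k\|\cA_{2^k}-\cA_{-2^k}\|_2^2\lc\|h\|_2^2$.

Suppose that for some $y$ there are $n$ nonoverlapping ranges $l_1\le|l|\le l_2$, with $l_2\ge2l_1$, on each of which $\cA_l(y)$ oscillates by more than $\gamma/(2\tau)$. Then one of the two variations, or the square function, is $\gc n^{1/3}/\tau$ at $y$. So the set $X$ of points $y$ with at least $\gamma K$ such ranges satisfies
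$$|X|\lc K^{-2/3}\tau^2\|h\|_2^2\lc K^{-2/3}\mu(Q)/u .$$

Call $i\in[3,K-6]$ {\it rough} for $p\in A_3$ if $\cA_l(y_p)$ oscillates by more than $\gamma/\tau$ on the range $r_{i+1}(p)\le|l|\le r_i(p)$. On this range, replacing $y_p$ by any $y\in\Pi_K(p,\theta_0)$ changes $\cA_l$ by at most $24\beta^5/\tau<\gamma/(4\tau)$. Hence if $p$ has at least $\gamma K$ rough indices, then $\Pi_K(p,\theta_0)\subset X$. By \eqref{U} and (C), these points have $\mu$-measure at most $4u|X|$. We now fix $K\ge16$ so large that this is at most $\gamma\mu(Q)$.

By averaging over $i$ we find an index $i\in[3,K-6]$ such that
$$A=\{p\in A_3:\ i\text{ is not rough for }p\}\quad\text{satisfies}\quad\bP(A)\ge1-20\gamma .$$
Let $p\in A$ and $q\in A\cap Q_i(p)$. The interval between $y_p$ and $y_q$ lies in $\Pi_2(p,\theta_0)\subset O$. Suppose that $|y_q-y_p|\ge r_{i+1}(p)$. Then $Q_{i+2}(q)\ne Q_{i+2}(p)$. By \eqref{sep}, both $r_{K-2}(p)$ and $r_{K-2}(q)$ are at most $\beta|y_q-y_p|$. Since $i$ is not rough for $p$, \eqref{near} gives
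\begin{equation}\label{slope}
\Big|\frac{x_q-x_p}{y_q-y_p}-v(p)\Big|\le\frac\gamma\tau+2\beta,\qquad v(p):=\cA_{r_i(p)}(y_p).
\end{equation}

\medskip
\noindent{\it Step 5: doubling the interval.} Call $p\in A$ a {\it corner} if there are $p',p''\in A\cap Q_i(p)$, at distance at least $r_{i+1}(p)/\beta$ from $p$, such that the lines $pp'$ and $pp''$ make an angle of at least $1/2$. By (iii) corners exist.

Suppose first that $\tau=1/100$, and let $p$ be a corner. By \eqref{lip} we have $|y_q-y_p|\ge|q-p|/601\ge r_{i+1}(p)$ for $q=p',p''$. By \eqref{slope} the slopes of the two lines differ by at most $200\gamma+4\beta<1/2$. This contradicts the angle condition. So $\tau<1/100$.

At a corner, one of the two lines makes an angle of at least $1/4$ with the $x$-axis. For the corresponding point $q$ we have $|y_q-y_p|\ge r_{i+1}(p)$ and $|x_q-x_p|\le4|y_q-y_p|$. By \eqref{slope} every corner lies in
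$$A^\flat=\{p\in A:|v(p)|\le5+\gamma/\tau\}.$$
Apply (iii) to the part of $A\setminus A^\flat$ in each member of $\cQ_i$. This shows that $\bP(A\setminus A^\flat)\le9/10$, so $\bP(A^\flat)\ge1/10-20\gamma$.

Fix $\theta=\theta_0+t$ with $|t|\le2\tau$. Let $p\in A^\flat$ and $q\in A\cap Q_i(p)$ with $|y_q-y_p|\ge r_{i+1}(p)$. By \eqref{slope},
$$|\pi_\theta(q-p)|\ge\big(\cos t-2\tau(6+2\gamma/\tau)\big)|y_q-y_p|\ge|y_q-y_p|/2 .$$
Hence for each open interval $I\supset\Pi_{i+1}(p,\theta)$, the set $A\cap Q_i(p)\cap\pi_\theta^{-1}I$ lies in the strip $|y-y_p|<2|I|$. By \eqref{U} at $\theta_0$, its measure is at most $8u|I|$.

Apply (C) in each member of $\cQ_i$. For all $p\in A$ outside a set of $\bP$-measure $80\gamma$, the set $A$ carries at least half the mass of $Q_i(p)\cap\pi_\theta^{-1}I$ for every open interval $I\ni\pi_\theta p$. Therefore
$$\bP\{p\in A_1:\rho_{i,i+1}(p,\theta)\le16u\}\ge1/10-100\gamma\ge1/20 .$$
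If $\theta\notin S$, then $\rho_{0,K}(p,\theta)>32u$ on $Q$. For the points $p$ just found this gives $\Delta(p,\theta)\ge1/(32u)$, so that $\theta\in B_p$. By Fubini's theorem and \eqref{Bp},
$$|[\theta_0-2\tau,\theta_0+2\tau]\setminus S|\le40\delta\tau\le\sqrt\delta\,\tau .$$
Thus \eqref{tau} holds for all $t\le2\tau$. This contradicts the maximality of $\tau$.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{sex}

Write $x=\sum x_kz^k$ for elements of $\mathbb F_2((z))$. Let $\mathcal B_j=\{x:x_k=0\text{ for }k<-j\}$, the ball of radius and measure $2^j$. We consider kernels supported on $\{(s,sa):a\in\mathcal B_0\}$ and view them as functions of $a$. For $\Omega,f\ge0$,
\begin{equation}\label{polar}
M_\Omega f(x,y)\ge2^{-j}\int_{|s|=2^j}\int_{\mathcal B_0}f(x+s,y+sa)\,\Omega(a)\,da\,ds .
\end{equation}
For each $n$ we construct a probability density $\Omega_n\le2^{Cn^3}$ such that $M_{\Omega_n}$ has weak type norm $\gc n$. Then $\Omega=\sum_kk2^{-k}\Omega_{2^k}$ proves the theorem.

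Put $H=n^2$, $L=n+2$ and $N=(H+1)L$. For $1\le g\le H$ let $d(g)=n+1-\lceil g/n\rceil$. Attach independent uniform bits $\epsilon(v)$ to the binary words $v$. For a word $v$ of length $H$ let
$$a(v)=\sum_{g=1}^H\big(v_gz^{gL-1}+\epsilon(v_1\dots v_g)\,z^{gL+d(g)}\big).$$
Let $\Omega_n$ be the uniform probability density on $\bigcup_v(a(v)+z^N\mathcal B_0)$, so that $\Omega_n\le2^N$. Let $f$ be $2^{N+H}$ times the indicator function of
$$\{(x,y)\in\mathcal B_n^2:x_1=\dots=x_N=0,\ y_L=y_{2L}=\dots=y_{HL}=0\}.$$
Then $\|f\|_1=|\mathcal B_n^2|$.

Fix $(x,y)\in\mathcal B_n^2$ with $x_1=1$, and let $1\le j\le n$. The integrand in \eqref{polar} vanishes unless $s_k=x_k$ for $1\le k\le N$. For such $s$, and for $a\in a(v)+z^N\mathcal B_0$, the condition $(y+sa)_{gL}=0$ reads
\begin{equation}\label{alive}
v_g+s_{-d(g)}\,\epsilon(v_1\dots v_g)=c_g .
\end{equation}
Here $c_g$ depends only on $x$, $y$, the word $v_1\dots v_{g-1}$ and the bits attached to its initial segments. Call a word {\it alive} for $s$ if it satisfies \eqref{alive} for all $g$ up to its length. The right side of \eqref{polar} is half the number of alive words of length $H$, averaged over $s_{-j+1},\dots,s_{-1}$. In this average $s_{-j}=1$ and $s_k=0$ for $k<-j$.

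If $s_{-d(g)}=0$, an alive word of length $g-1$ has exactly one alive child. If $s_{-d(g)}=1$, its two children are alive independently, each with probability $1/2$. Let $Z_j$ be the number of alive words of length $g_j=(n-j+1)n$. Conditionally on the bits of the words of length at most $g_j-n$, it is distributed as the $n$th generation of a critical Galton--Watson process. The Kolmogorov--Yaglom theorem \cite[Ch.~I]{an} shows that $Z_j\ge n$ with conditional probability $\gc1/n$. So with probability $\gc1$ some $j$ has $Z_j\ge n$. Take the largest such $j$, and condition on $j$ and on the bits of the words of length at most $g_j$.

For a word $v$ of length $g\ge g_j$ let $\kappa(v)$ be the proportion of the choices of $s_{-j+1},\dots,s_{-1}$ for which $v$ is alive. Then $X_g=\sum_{|v|=g}\kappa(v)$ is a martingale starting at $Z_j$. The contributions of different words $v$ to $X_{g+1}-X_g$ are conditionally independent, have mean zero, and are bounded by $\kappa(v)$.

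Suppose a word is alive for both $s$ and $s'$. The expected number of its children alive for both is $1$ if $s$ and $s'$ agree in the relevant digit, and $1/2$ otherwise. Averaging over $s$ and $s'$ gives
$$\mathbb E\sum_{|v|=g}\kappa(v)^2\le Z_j\,(3/4)^{\lceil(g-g_j)/n\rceil}.$$
Hence $X_H$ has variance $\lc nZ_j\le Z_j^2$. By the Paley--Zygmund inequality, $X_H\ge n/2$ with probability $\gc1$. On this event $M_{\Omega_n}f(x,y)\ge n/4$. By Fubini's theorem there is a choice of the bits for which this holds on a fixed proportion of $\mathcal B_n^2$. \qed

\section{Open problems}\label{sopen}

\subsection{\it The optimal class in the plane}
Is $M_\Omega$ of weak type $(1,1)$ whenever $\Omega\in L(\log L)^\alpha(S^1)$ for some $\alpha>0$? Each admissible exponent $c$ in Proposition \ref{pproj} gives the range $\alpha>(1-c)/(3-c)$. So the answer is yes if that proposition holds for every $c<1$.

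\subsection{\it Odd singular integrals}
The corresponding question for the singular integral with odd kernel $\Omega(y)|y|^{-2}$, and for its maximal truncation, is recorded in \cite{zj}. Our proof takes a maximum over the stopping radii. For the singular integral their contributions must be added, and we have not proved the orthogonality that this requires.

\begin{thebibliography}{99}

\bibitem{an} K. B. Athreya and P. E. Ney, {\it Branching processes}, Springer, 1972.

\bibitem{bes} A. S. Besicovitch, {\it On the fundamental geometrical properties of linearly measurable plane sets of points (III)}, Math. Ann. 116 (1939).

\bibitem{bo} J. Bourgain, {\it Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

\bibitem{cjw} Y. Chen, Z. Ji and X. Wang, {\it An answer to Stein's open problem on weak $(1,1)$ bounds for rough maximal operators}, arXiv:2612.23352.

\bibitem{ch} M. Christ, {\it Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988).

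\bibitem{cr} M. Christ and J. L. Rubio de Francia, {\it Weak type $(1,1)$ bounds for rough operators, II}, Invent. Math. 93 (1988).

\bibitem{dab} D. D\k{a}browski, {\it Favard length and quantitative rectifiability}, arXiv preprint, 2024.

\bibitem{npv} F. Nazarov, Y. Peres and A. Volberg, {\it The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz 22 (2010).

\bibitem{s96} A. Seeger, {\it Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. 9 (1996).

\bibitem{s14} A. Seeger, {\it A weak type bound for a singular integral}, Rev. Mat. Iberoam. 30 (2014).

\bibitem{stw} A. Seeger, T. Tao and J. Wright, {\it Singular maximal functions and Radon transforms near $L^1$}, Amer. J. Math. 126 (2004).

\bibitem{st} E. M. Stein, {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton Univ. Press, 1993.

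\bibitem{tao} T. Tao, {\it A quantitative version of the Besicovitch projection theorem via multiscale analysis}, Proc. London Math. Soc. 98 (2009).

\bibitem{zj} D. Zheng and J. Jiang, {\it Weak type $(1,1)$ counterexamples for singular integrals with odd kernels in $H^1\cap L(\log\log L)^\beta$}, arXiv:2612.27935.

\end{thebibliography}

\end{document}
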